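\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\red}{red}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bb}{\mathbf{b}}

\title{Ramsey theory of hypergraphs of bounded VC$_2$-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

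\begin{abstract}
We prove that the double exponential upper bound on the two-color Ramsey number of triples drops by almost a full exponential for hypergraphs of bounded VC$_2$-dimension. Formally, every $3$-uniform hypergraph of VC$_2$-dimension at most $d$ on $N\ge 2^{n^{C(\log n)^2}}$ vertices contains a clique or an independent set of size $n$, where $C=C(d)$. The analogous statement for four colors is false.
\end{abstract}

\section{Introduction}

Let $R_r(n)$ be the least $N$ such that every $r$-uniform hypergraph on $N$ vertices has a homogeneous set, that is, a clique or an independent set, of size $n$. Erd\H{o}s, Hajnal and Rado \cite{ER,EHR} proved that
$$\tw_{r-1}(\Omega(n^2))<R_r(n)<\tw_r(O(n))$$
for $r\ge3$, where $\tw_1(x)=x$ and $\tw_{k+1}(x)=2^{\tw_k(x)}$. Closing this gap reduces to the case $r=3$, where they conjectured that the upper bound is correct. The main evidence is the stepping-up construction of Erd\H{o}s and Hajnal (see \cite{GRS}), which gives a double exponential lower bound with four colors.

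The tower is known to be lower for several structured families. Conlon, Fox, Pach, Sudakov and Suk \cite{CFPSS} saved one exponential for semialgebraic hypergraphs. Adibelli and Tomon \cite{AT} bounded the height in terms of the degree $D$ of the defining polynomials. Their proof covers \emph{quasi-algebraic} hypergraphs, which are defined by signs of sums of functions of $D$ vertices, and it improves on the general bound when $r$ is large compared to $D$. One exponential is also saved for hypergraphs of bounded VC-dimension \cite{FPS,NSS,SWZ}. Adibelli and Tomon ask which natural families admit such an improvement.

For triples, it has been unclear whether a general hereditary restriction helps at all. Erd\H{o}s and Hajnal \cite{EH} proved that a graph with a forbidden induced subgraph has a homogeneous set of size $e^{\Omega(\sqrt{\log N})}$. Conlon, Fox and Sudakov \cite{CFS12} considered whether a $3$-uniform hypergraph with a forbidden induced subhypergraph similarly beats the Erd\H{o}s--Rado bound $\log\log N$, and suspected that this fails in general. Positive results concern special restrictions, such as forbidden cliques \cite{CFS10} or forbidden order-size pairs \cite{AGS}.

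We treat every class that omits some tripartite pattern. These are the classes of bounded VC$_2$-dimension, a notion that comes from model theory \cite{CPT} and governs hypergraph regularity \cite{CT,TW}.

\begin{definition}
The \textbf{VC$_2$-dimension} of a $3$-uniform hypergraph $H$ is the largest $d$ for which there are $d$-element sets $X,X'$ such that every subset of $X\times X'$ equals $\{(x,x'):\{x,x',z\}\in E(H)\}$ for some vertex $z$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $d$ there is $C$ such that the following holds. Every $3$-uniform hypergraph of VC$_2$-dimension at most $d$ on
$$N\ge 2^{n^{C(\log n)^2}}$$
vertices contains a clique or an independent set of size $n$.
\end{theorem}

Equivalently, there is a homogeneous set of size $\exp(\Omega((\log\log N)^{1/3}))$. To our knowledge, nothing better than $\Omega(\log\log N)$ has been published for this class. The class contains the hypergraphs whose links have bounded VC-dimension, and the quasi-algebraic hypergraphs of \cite{AT} with $D=2$.

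It also contains every color class of a stepping-up coloring. Indeed, the link of $z$ on $X\times X'$ is determined by the position of $z$ in the binary tree spanned by $X\cup X'$ and by $O(|X|)$ further bits. Hence Theorem \ref{thm:main} is false for four colors, and its proof has to use the number of colors. The theorem shows that no construction of bounded VC$_2$-dimension, and in particular no such variant of stepping-up, can prove the conjecture of Erd\H{o}s, Hajnal and Rado. Cups and caps give a lower bound $2^{\Omega(n)}$ in this class, so the first exponential is needed.

The Erd\H{o}s--Rado argument \cite{ER} finds a vertex $z$ and an ordered set of $(\log N)^{\Omega(1)}$ vertices in which an $r$-set is an edge exactly when its first $r-1$ vertices form an edge with $z$. Applying it $r-3$ times gives the following.

\begin{corollary}
Let $H$ be an $r$-uniform hypergraph in which the link of every $(r-3)$-set has VC$_2$-dimension at most $d$. If $H$ has at least $\tw_{r-1}(n^{C(\log n)^2})$ vertices, where $C=C(r,d)$, then it has a homogeneous set of size $n$.
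\end{corollary}

The assumption on the dimension is used only through Lemma \ref{lem:predict}. We have not been able to remove it, so we obtain no new bound on $R_3(n)$ itself.

\medskip
\noindent\textbf{Organization.} Section \ref{sec:prelim} contains notation and auxiliary results, and Section \ref{sec:outline} outlines the proof. Section \ref{sec:pairwise} proves a structural lemma about distributions defined by pairs. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Let $H$ have vertex set $V$ and VC$_2$-dimension at most $d$. We treat $d$ as a constant and assume that $n$ is large. A triple in $V^3$ is \emph{red} if it forms an edge and \emph{blue} otherwise, and $\one_{\red}$ is the indicator of being red. Logarithms are natural.

Let $h_0=\lceil\log_2n\rceil$, $B_h=2(16n^2)^{h_0-h}$ and $\eps=n^{-30}$. Choose integers
$$B_0\ll\omega^{-1}\ll\gamma^{-1}\ll M\ll\ell\ll K\ll\delta^{-1}\ll\theta^{-1}\ll u\ll\kappa^{-1},$$
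each a sufficiently large constant power of the previous one. All of them are $e^{O(\log^2n)}$. Put
$$Y=K/\omega^2,\quad S=\delta^{-5},\quad\eta=\delta^{20},\quad R_0=1,\quad R_{h+1}=3nR_h/\kappa^3+1,\quad s=R_{h_0}/\kappa^2.$$
It suffices to prove Theorem \ref{thm:main} when $|V|=N=\lceil2\exp(R_{h_0}^2s)\rceil$, since then $\log\log N=O(\log^3n)$.

\subsection{Entropy}

Two measures are \emph{$\xi$-close} if their $\ell^1$-distance is at most $\xi$. We write $D(\cdot\|\cdot)$ for relative entropy and $I$ for mutual information. The total correlation $\TC$ of a random tuple is the relative entropy of its law with respect to the product of its marginals. For a distribution $\pi$ on $V^2$ with marginals $\pi_1,\pi_2$, its \emph{density} is $\pi/(\pi_1\otimes\pi_2)$, its mutual information is $I(\pi)$, and its transpose is $\pi^T$.

A \emph{decomposition} of a distribution $\mu$ is a finite convex combination $\mu=\sum p_w\mu_w$. We identify it with a random label $W$, jointly distributed with $x\sim\mu$. It \emph{depends on} a set of coordinates if the law of $W$ given $x$ depends only on these. We have
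\begin{equation}\label{eq:chain}
\E D(\mu_W\|\nu)=D(\mu\|\nu)+I(W;x),\qquad \E\TC(\mu_W)-\TC(\mu)=I(W;x)-\sum_iI(W;x_i).
\end{equation}
We also use Pinsker's inequality, and the fact that the negative part of $\log(\mu/\nu)$ has $\mu$-mean at most $1$.

\begin{lemma}\label{lemma0}\label{lem:predict}
There is $c=c(d)>0$ with the following property. Let $(x_i),(y_j),(z_k)$, with $0\le i,j,k\le\ell$, be random vertices whose joint law is invariant under permuting each sequence. Then the color of $(x_0,y_0,z_0)$ can be predicted from the colors of the other triples $(x_i,y_j,z_k)$ with error probability at most $\ell^{-c}$.
\end{lemma}

\begin{proof}
Let $q=2^{(d+1)^2}$. The family of all possible arrays of colors shatters no $q\times q\times q$ box. By a theorem of Erd\H{o}s \cite{E64}, a subset of $\{0,\dots,\ell\}^3$ containing no such box has size $O(\ell^{3-1/q^2})$. By the Sauer--Shelah lemma, there are at most $\exp(\ell^{3-c})$ arrays. The chain rule and symmetry show that one entry has entropy at most $\ell^{-c}$ given all the others. The error of the most likely guess is at most this entropy.
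\end{proof}

\subsection{Spread kernels}

A \emph{kernel} is a function $g:V^2\to[0,e^Y]$. It is \emph{$\xi$-spread} on a pair of distributions $(\alpha,\beta)$ if, for independent $x\sim\alpha$, $y\sim\beta$ and all $\varphi,\psi:V\to[0,1]$,
$$\E\, g(x,y)\varphi(x)\psi(y)\le(1+\xi)\,\E\varphi\,\E\psi+\xi e^{-S}.$$
It is enough to check this for indicator functions. The kernel is \emph{$\xi$-regular} if also $\E g\ge1-\xi$. If $g$ is $\xi$-spread, $g'\le g$, $\alpha'\le A\alpha$ and $\beta'\le A\beta$, then $g'$ is $A^2\xi$-spread on $(\alpha',\beta')$. Moreover, for $U:V\to[0,e^{K^4}]$,
\begin{equation}\label{eq:upper}
\alpha\big(\{x:\E_y\,g(x,y)U(y)>(1+\xi)\E U+\xi\}\big)\le e^{K^4-S},
\end{equation}
as we see by taking $\varphi$ to be the indicator of this set.

\begin{definition}
A \textbf{complex} on $q\le K$ vertices consists of distributions $\alpha_1,\dots,\alpha_q$ and kernels $g_{ij}(x,y)=g_{ji}(y,x)$. Its \textbf{measure} is $\nu(x)=\prod_i\alpha_i(x_i)\prod_{i<j}g_{ij}(x_i,x_j)$. The degree of $x$ in $g_{ij}$ is $\E_{y\sim\alpha_j}g_{ij}(x,y)$. The complex is \textbf{tidy} if, for all $i\ne j$, the kernel $g_{ij}$ is $\delta^6$-spread and the points of degree less than $1-\delta^3$ have $\alpha_i$-measure at most $e^{-S/2}$.
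\end{definition}

A tidy complex remains tidy if we delete a vertex, or add a copy of a vertex, joined to the original by the kernel $1$.

\begin{lemma}\label{lem:tidy}
Suppose that all kernels of a complex are $\delta^{10}$-regular. Let $X_i$ be the set of points of degree at least $1-\delta^4$ in every $g_{ij}$. Then $\alpha_i(X_i)\ge1-\delta^5$, and conditioning each $\alpha_i$ on $X_i$ gives a tidy complex.
\end{lemma}

\begin{proof}
By \eqref{eq:upper}, degrees are at most $1+2\delta^{10}$ outside a set of measure $e^{K^4-S}$. Their mean is at least $1-\delta^{10}$, so the first assertion follows from Markov's inequality. For the second, apply \eqref{eq:upper} to the indicator of $V\setminus X_j$.
\end{proof}

The next lemma uses the decoupling and unbalancing arguments of Kelley, Lovett and Meka \cite{KLM}; see also \cite{AFKLM,FHHK}. We include the proof, because we need polynomial dependence on the number of vertices.

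\begin{lemma}\label{lem:star}
In a tidy complex, let $k$ be a vertex, let $T$ be a set of other vertices, and let $|\psi(x_T,x_k)|\le1$. Then
$$\Big|\E_{x_k}\psi\prod_{i\ne k}g_{ik}-\E_{x_k}\psi\prod_{i\in T}g_{ik}\Big|\le\delta$$
outside a set of $\prod_{i\neq k}\alpha_i$-measure at most $e^{-K^5}$.
\end{lemma}

\begin{proof}
Write $z=x_k$ and $U\circ U(x,x')=\E_zU(x,z)U(x',z)$. Let $p=4K^5$ and $p'=p/\delta^3$. Iterating \eqref{eq:upper}, the $z$-average of a product of at most $2K$ kernels, taken at independent first arguments, is at most $1+\delta^5$ except with probability $2Ke^{K^4-S}$. The exception has no effect on moments of order at most $p'$, beyond an additive term $1$.

Order the vertices so that $T$ comes first. Fix $i\notin T$, and let $U=\psi\prod_{j<i}g_{jk}$, where $j\neq k$. Then $\|U\circ U\|_p\le2$. Let $a(x)$ be the degree of $x$ in $g=g_{ik}$. Put $f=g/a-1$ where $a\ge1-\delta^3$, and $f=0$ elsewhere. Then $0\le1+f\circ f\le\max(1,(1+3\delta^3)g\circ g)$. Every moment of $f\circ f$ is an average of squares, so
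$$\binom{p'}{p}\|f\circ f\|_p^p\le\E(1+f\circ f)^{p'}\le e^{5p},$$
and $\|f\circ f\|_p\le e^5\delta^3$. Expanding the $p$-th power and applying the Cauchy--Schwarz inequality gives
$$\|\E_zUf\|_p^2\le\|U\circ U\|_p\|f\circ f\|_p\le2e^5\delta^3.$$
As $g-1=af+(a-1)$ where $a\ge1-\delta^3$, we get $|\E_zU(g-1)|\le3\delta^{4/3}$ except with probability $e^{-2K^5}$. Summing over $i\notin T$ finishes the proof.
\end{proof}

We refer to Lemma \ref{lem:star} as \emph{integrating out} $x_k$, and call its exceptional sets \emph{negligible}. All our integrands are at most $e^{2K^4}$, so negligible sets contribute less than $e^{-K^4}$. In particular, a tidy complex on $q$ vertices has total measure $1\pm2q\delta$.

\subsection{Ladders}

A \emph{level} is a symmetric distribution $\lambda$ on $V^2$. It is a \emph{$B$-level} if $\lambda\le B\,\alpha\otimes\alpha$, where $\alpha$ is its marginal. The following notion is in the spirit of Shelah's $2$-rank.

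\begin{definition}
Let $\cF$ be a family of levels, let $r_0\ge0$ be an integer, and let $\cG_{r_0}$ be an up-closed family of nonempty subsets of $V$. The \textbf{ladder} $(\cG_r)_{r\ge r_0}$ is defined recursively. A distribution $\alpha$ is \textbf{$r$-robust} if every set of $\alpha$-measure at least $e^{-rs}$ is in $\cG_r$. A set is in $\cG_{r+1}$ if it supports the marginal of some level in $\cF$, and this marginal is $r$-robust.
\end{definition}

The families $\cG_r$ are up-closed and decreasing. An average of $r$-robust distributions is $r$-robust. If $\alpha$ is $(r+1)$-robust and $\alpha'\le e^s\alpha$, then $\alpha'$ is $r$-robust.

\begin{lemma}\label{lem:ladder}
Let $\cG,\cG^0,\dots,\cG^m$ be the ladders of $\cF,\cF_0,\dots,\cF_m$, all starting from the same family $\cG_r$. Suppose that for every level in $\cF$ whose marginal $\alpha$ is supported in $X$, some $\cF_j$ contains a level with marginal at most $e^s\alpha$. If $X\in\cG_{r+k_0+\dots+k_m+1}$, then $X\in\cG^j_{r+k_j}$ for some $j$.
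\end{lemma}

\begin{proof}
Use induction on $k=\sum k_j$. The statement is trivial if some $k_j=0$. Otherwise, take a level of $\cF$ whose marginal $\alpha$ is $(r+k)$-robust and supported in $X$, and a level of some $\cF_j$ with marginal $\alpha'\le e^s\alpha$. If $\alpha'$ is $(r+k_j-1)$-robust for $\cG^j$, we are done. If not, some $X'\subset X$ outside $\cG^j_{r+k_j-1}$ has $\alpha(X')\ge e^{-(r+k_j)s}$, so $X'\in\cG_{r+k}$. The induction hypothesis, with $k_j-1$ in place of $k_j$, gives $X'\in\cG^i_{r+k_i}$ for some $i\ne j$.
\end{proof}

\section{Proof outline}\label{sec:outline}

Assume that there is no red clique of size $n$. As in \cite{EH}, we double the size of a blue structure $\log_2n$ times. Each doubling costs a factor $e^{O(\log^2n)}$ in the length of the ladder, and the first ladder has length polynomial in $\log N$.

To carry out one doubling, we try to grow a random red clique $(a,b_1,\dots,b_m)$ by splitting $a$ into a pair $(a,a')$ drawn from a level. The vertices $b_j$ remain random. Hence it is enough that, for every $j$, a small fraction of the possible $b_j$ make $(a,a',b_j)$ red. If no such level exists, Lemma \ref{lem:ladder} and induction give a blue structure $A$ in the range of $a$ whose pairs are blue with almost every $b_j$, for some $j$. This is where we use that there are two colors. If the range of $b_j$ also holds a blue structure whose pairs are blue with almost every $a$, the two structures merge.

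There are two difficulties. First, a blue structure may exist on one side only, and the side may change whenever the distribution is refined. We encode this in a symmetric game, in which each player tries to produce a blue structure on their own side. By symmetry, every new pair $(a,a')$ has an orientation in which the second player can answer the first.

Second, the random clique must stay pseudorandom through up to $n$ splittings, without any parameter growing at each step. We therefore minimize a single potential, made of the values of the games and of entropy terms. A near-minimizer is close to the measure of a tidy complex. Conditioning on new red triples destroys this structure, and Lemma \ref{lem:predict} restores it. Thus a near-minimizer can be extended by one vertex, which lowers the potential by a constant and gives a contradiction.

\section{Pairwise distributions}\label{sec:pairwise}

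A distribution $\mu$ on $V^q$ is \emph{pairwise} if it is proportional to $\prod_ew_e(x_e)$, where $e$ ranges over sets of one or two coordinates and $0\le w_e\le1$. We write $\mu_i$ and $\pi_e$ for its marginals on coordinates and on pairs.

\begin{lemma}\label{lem:structure}
Let $\mu$ be pairwise, let $q\le n$, and let $\log N\le L\le e^{\sqrt K}$. Suppose that
\begin{itemize}
\item[(a)] $\pi_{ij}(X\times X')\le(1+\eta)\mu_i(X)\mu_j(X')+\eta e^{-S}$ for all $i\ne j$ and $X,X'\subset V$;
\item[(b)] each event $\{w_e<e^{-L}\}$, and each event $\{\text{the density of }\pi_e\text{ exceeds }e^Y\}$, has probability at most $e^{-K/4}$.
\end{itemize}
Then there is a tidy complex $(\alpha_i,g_e)$, with measure $\nu$, that has the following properties.
\begin{itemize}
\item[(i)] Each $\alpha_i$ is $\mu_i$ conditioned on a set of measure at least $1-e^{-K/5}$. Wherever $g_{ij}\ne0$, it equals the density of $\pi_{ij}$ and $|\log g_{ij}|\le Y$. It is $2\eta$-spread, and $g_{ij}\,\alpha_i\otimes\alpha_j$ is $e^{-K/6}$-close to $\pi_{ij}$.
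\item[(ii)] If $|e|\le2$, $|f|=2$, $|\psi(x_e)|\le1$ and $|h(x_f)|\le e^{K/20}$, then
$$\Big|\int\psi h\,d\nu-\E_\mu\big[\psi\,\E_\mu(h\mid x_{e\cap f})\big]\Big|\le\delta^{0.9}(\E_\mu|h|+1).$$
\item[(iii)] $\nu$ is $\delta^{1/3}$-close to $\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $q\ge2$. Obtain $g_{ij}$ from the density of $\pi_{ij}$ by setting it to zero in three cases: it lies outside $[e^{-K},e^Y]$; one of $w_i,w_j,w_{ij}$ is below $e^{-L}$; or one of $\mu_i(x_i),\mu_j(x_j)$ is below $e^{-K}/N$. This removes $\pi_{ij}$-mass at most $5e^{-K/4}$. All degrees were exactly $1$, so Lemma \ref{lem:tidy} deletes $\mu_i$-mass at most $5ne^{-K/4}/\delta^4$. This gives (i).

For (ii), integrate out the vertices outside $e\cup f$, and then those of $e\setminus f$. Outside a negligible set of $x_i$, the measure $g_{ij}(x_i,\cdot)\alpha_j$ is $2\delta^3$-close to the law of $x_j$ given $x_i$. So the integral equals $\E_\mu[h\cdot(\E_\mu(\psi\mid x_{e\cap f})\pm O(n\delta))]$, up to an additive $e^{-K/10}$. This gives (ii).

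For (iii), write $\log(\mu/\nu)=\Theta:=\sum_{|f|=2}h_f(x_f)$ on the support of $\nu$. We can take $|h_f|\le KL$ everywhere, since the normalizing constant of $\mu$ lies between $e^{-n^2L}$ and $N^n$. The support of $\nu$ misses $\mu$-mass at most $n^2e^{-K/6}$, and $\mu\log(\mu/\nu)\ge\mu-\nu$. Hence $\E_\mu\Theta\ge-\delta^{0.9}$. Put $\Sigma=n^2+\sum_f\E_\mu|h_f|$. By (ii) with $\psi=1$,
\begin{equation}\label{eq:convex}
\int(e^\Theta-1-\Theta)\,d\nu\le3\delta^{0.9}\Sigma,
\end{equation}
and therefore $\int|\Theta|\,d\nu=O(\delta^{0.45}\Sigma)$.

We now improve the representation of $\Theta$, as in the Hoeffding decomposition. For $|e|\le2$, let $\Theta_e=\sum_f\E_\mu(h_f\mid x_{e\cap f})$. Checking each $h_f$ separately shows that
$$\Theta=\sum_{|e|=2}\Theta_e-(q-2)\sum_i\Theta_{\{i\}}+\binom{q-1}{2}\Theta_\emptyset.$$
By (ii) with $\psi=\operatorname{sign}\Theta_e$, we have $\E_\mu|\Theta_e|=O(\delta^{0.45}\Sigma)$. So $\Theta$ is again a sum of functions of pairs, with $\Sigma$ replaced by at most $n^2+\Sigma/2$, and with the supremum norm multiplied by at most $n^5$. After $O(\sqrt K)$ repetitions we have $\Sigma\le3n^2$, while the norms stay below $e^{K/20}$. Now \eqref{eq:convex} gives $\int|e^\Theta-1|\,d\nu=O(n\delta^{0.45})$, which implies (iii).
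\end{proof}

\section{Hypergraphs of bounded VC$_2$-dimension}\label{sec:proof}

Throughout this section, $H$ has no clique of size $n$. A \emph{graph} is a symmetric set of pairs of distinct vertices.

\begin{definition}
Let $\cH$ be a family of graphs. A \textbf{blue complex of height $h$ in $\cH$} is a complex on $2^h$ vertices such that every kernel is $2^hn^5\eta$-regular, every measure $g_{ij}\,\alpha_i\otimes\alpha_j$ is supported on a member of $\cH$, and
$$\E\,g_{ij}g_{jk}g_{ik}\one_{\red}(x_i,x_j,x_k)\le2^hn^{-6}\quad\text{for all distinct }i,j,k.$$
\end{definition}

\begin{proposition}\label{prop:main}
Let $h\le h_0$, and let $(\cG_r)_{r\ge r_0}$ be a ladder of the family of all $B_h$-levels supported on members of $\cH$. For every $X\in\cG_{r_0+R_h}$, there is a blue complex of height $h$ in $\cH$ whose distributions are $r_0$-robust and supported in $X$.
\end{proposition}

For $h=0$ this follows from the definition of a ladder. In the next four subsections, we assume that it holds for some $h<h_0$ and fails for $h+1$, with counterexample $\cH,\cG,X$, and we derive a contradiction. All distributions of vertices are supported in $X$. Put
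$$t=2^h,\qquad B=B_{h+1},\qquad v=R_h/\kappa^3,\qquad R=3nv.$$
Since $X\in\cG_{r_0+R+1}$, there is an $(r_0+R)$-robust distribution.

For distributions $\pi$ on $V^2$ and $\beta$ on $V$, and for $a,a'$ in the support of $\pi_1$, define
$$\red_{\pi,\beta}(a,a')=\sum_b\frac{\pi(b\mid a)\,\pi(b\mid a')}{\beta(b)}\,\one_{\red}(a,a',b).$$
Let $\cH^\pi$ be the family of graphs $\{(a,a')\in E:\red_{\pi,\beta}(a,a')\le\eps\}$, over all $E\in\cH$ and all $\beta$. We say that $\pi$ is \emph{$1$-closed} if $\pi_1$ is the average of the $t$ distributions of a blue complex of height $h$ in $\cH^\pi$, and these distributions are $(r_0+1)$-robust. We say that $\pi$ is \emph{$2$-closed} if $\pi^T$ is $1$-closed.

\subsection{The game}

An \emph{anchor} is a pair $(i,\alpha_0)$, where $0\le i<R$ is an integer and $\alpha_0$ is $(r_0+R-i)$-robust. The \emph{depth} of a distribution $\alpha$ with this anchor is $i+D(\alpha\|\alpha_0)$, which we require to be finite. If a decomposition $W$ keeps the anchor of a random vertex $a$, then by \eqref{eq:chain} its expected depth increases by exactly $I(W;a)$.

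A \emph{position} $P$ is a distribution $\pi$ supported on a member of $\cH$, with an anchor for each marginal. We write $I(P)=I(\pi)$. A \emph{move} is a decomposition of $\pi$ into positions $P_W$, with any anchors. Let $\Delta I=\E I(P_W)-I(P)$, and let $\Delta_k$ be the positive part of the expected increase in the depth of the $k$-th marginal. The costs of the move for the two players are
$$c_1=\Delta I/K+\Delta_1/v+\Delta_2/u,\qquad c_2=\Delta I/K+\Delta_1/u+\Delta_2/v.$$
In a turn, player $k$ makes a move and pays its cost to the opponent. Then player $k$ either resigns and pays $1$, or passes the turn. Passing is allowed only at a $k$-closed position. Formally, let $(F,G)$ be the least solution of
$$F(P)=\sup\big(\E\, G^+(P_W)-c_1\big),\qquad G(P)=\inf\big(\E\, F^-(P_W)+c_2\big),$$
where the supremum and infimum are over moves. Here $G^+=\max(-1,G)$ at $1$-closed positions and $G^+=-1$ elsewhere, while $F^-=\min(1,F)$ at $2$-closed positions and $F^-=1$ elsewhere. The right-hand sides are monotone, and they preserve the bounds $-1\le F\le1+I/K$ and $-1-I/K\le G\le1$. So a least solution within these bounds exists by the Knaster--Tarski theorem.

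\begin{lemma}\label{lem:game}
\begin{itemize}
\item[(i)] For every move, $\E F(P_W)\le F(P)+c_1$.
\item[(ii)] If $P$ is $1$-closed, then $G(P)\le F(P)$.
\item[(iii)] $F(P)+G(P^T)\le0$.
\end{itemize}
\end{lemma}

\begin{proof}
A composition of moves is a move, and its cost is at most the expected sum of the costs. This gives (i). The trivial move gives (ii). Finally, $P\mapsto(-G(P^T),-F(P^T))$ is also a solution, which gives (iii).
\end{proof}

\subsection{The potential}

A \emph{state} is a random tuple $(a,\bb)=(a,b_1,\dots,b_m)$, where $0\le m<n$, together with an anchor for each coordinate. We require that its law $\mu$ is pairwise, with given weights $w_e$, and that each $(a,b_j)$ defines a position $P_j$. Let $\err$ be the probability that some triple of coordinates is blue. Let $\Lambda=\E\sum_e\log(1/w_e)$ and $\chi=\kappa^3/\log N$. The \emph{potential} of the state is
$$\Omega=\sum_{j=1}^m\Big(F(P_j)-\frac{I(P_j)}K-\frac12\Big)+\frac{(2-\omega)I(a;\bb)+\omega\TC(a,\bb)}K+\frac{\TC(\bb\mid a)}u+\frac{\dep(a)}v+M\err+\chi\Lambda.$$
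Let $\Omega^*$ be its infimum over all states. A state with $m=0$ and depth $0$ shows that $\Omega^*\le\kappa^3$.

A decomposition $W$ that depends on at most two coordinates has pairwise pieces, as we may multiply one weight by $\Pr(W=w\mid a,\bb)$. This increases the mean of $\Lambda$ by at most the logarithm of the number of pieces. We write $\Delta$ for expected changes, and anchors are kept unless we say otherwise. If only the anchor of $a$ may change, Lemma \ref{lem:game}(i) gives
\begin{equation}\label{eq:master}
\Delta\Omega\le\frac{(2-\omega)\Delta I(a;\bb)+\omega\Delta\TC(a,\bb)}K+\frac{\Delta\TC(\bb\mid a)+\sum_jI(W;b_j)}u+\frac{n\Delta_1}v+\chi\Delta\Lambda.
\end{equation}
For a number $y$, let $\Omega[j,y]$ be the potential with $F(P_j)$ replaced by $y$.

\begin{lemma}\label{lem:delete}
Every state satisfies $\Omega[j,y]\ge\Omega^*+y-\frac12+\frac{I(P_j)}{2K}$, and
\begin{equation}\label{eq:lower}
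\Omega\ge-\frac{3n}2+\frac\omega{2K}\TC(a,\bb)+\frac{\dep(a)}v+M\err+\chi\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Condition on the value of $b_j$ and discard this coordinate. The result is a state. Let $J=\sum_{l\ne j}I(b_l;b_j)$. In expectation, $I(a;\bb)$ drops by $I(P_j)$ and $\TC(a,\bb)$ drops by $I(P_j)+J$. None of $\TC(\bb\mid a)$, $\err$ and $\Lambda$ increases. The depths contribute at most $nI(P_j)/v+J/u$. So the expected new potential is at most
$$\Omega[j,y]-y+\frac12-\frac{I(P_j)+\omega J}{2K},$$
which proves the first assertion. The same estimate holds with the last three terms of the potential omitted. Discarding all $b_j$ in turn and using $F\ge-1$ gives \eqref{eq:lower}.
\end{proof}

\begin{lemma}\label{lem:reply}
For every state and every $j$, there is a decomposition $W$ into states, depending on $(a,b_j)$, such that $\Omega'_W:=\Omega_W[j,F^-(P_{j,W})]$ satisfies
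$$\E\,\Omega'_W\le\Omega[j,G(P_j)]+4\kappa^3-\frac1u\sum_{l\ne j}\big(I(W;b_l)+I(W;b_l\mid a)\big).$$
In each piece, either $P_{j,W}$ is $2$-closed and $\Omega'_W=\Omega_W$, or $\Omega'_W\ge\Omega^*+\frac12$.
\end{lemma}

\begin{proof}
Take a move within $\kappa^3$ of the infimum that defines $G(P_j)$, and use its anchors for $a$ and $b_j$. By Carath\'eodory's theorem, we may assume that it has at most $N^3$ pieces. The $j$-th summand of the potential changes by at most $\kappa^3-2\Delta I/K-\Delta_1/u$. By \eqref{eq:chain},
$$\Delta I(a;\bb)\le\Delta I,\qquad\Delta\TC(a,\bb)=\Delta I-\sum_{l\ne j}I(W;b_l),\qquad\Delta\TC(\bb\mid a)=-\sum_{l\ne j}I(W;b_l\mid a).$$
The other summands and $\dep(a)/v$ increase by at most $n\Delta_1/v+\sum_{l\ne j}I(W;b_l)/u$ in total. On adding up, the terms $\Delta I$ cancel, and the inequality follows. If the first alternative fails for a piece, then $F^-=1$ there, and we apply Lemma \ref{lem:delete}.
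\end{proof}

Call a state \emph{good} if $\Omega\le\Omega^*+\kappa$. By \eqref{eq:lower}, a good state has $\err<1$, so some tuple in its support has only red triples. Hence $m\le n-2$.

\begin{lemma}\label{lem:good}
For every good state, there is a state with the same anchors and potential at most $\Omega^*+4\kappa$, whose law is $\kappa^{1/3}$-close to the original one and satisfies the assumptions of Lemma \ref{lem:structure} with $L=3n/\chi$.
\end{lemma}

\begin{proof}
Consider finite sequences of decompositions, each depending on at most two coordinates and chosen separately in each piece. Choose one that minimizes the mean of $\min(\Omega,1)+\theta D(\mu'\|\mu)$ over its final pieces $\mu'$, up to an error $e^{-3S}$. By Markov's inequality, some piece satisfies $\Omega-\Omega^*+\theta D(\mu'\|\mu)\le4\kappa$, and has the property that every further such decomposition $W$ satisfies
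\begin{equation}\label{eq:stable}
\Delta\min(\Omega,1)+\theta J\ge-e^{-2S},\qquad\text{where }J=I(W;a,\bb).
\end{equation}
Pinsker's inequality gives the required closeness. From now on we work in this piece.

Suppose that an event in (b) has probability $p>e^{-K/4}$, and let $W$ be its indicator. Then $J\le pK/3$ and $\Delta\Lambda=0$. Conditioned on the event, either $\chi\Lambda\ge3n$, or the pair in question has mutual information at least $Y-2\log(1/p)\ge Y-K$. In both cases the potential is at least $2$ by \eqref{eq:lower}. By \eqref{eq:master}, the left side of \eqref{eq:stable} is at most $(2/K+3n/u+\theta)J-p\le-p/5$, a contradiction.

Suppose that (a) fails for a rectangle $X'\times X''$ of probability $p$, in the coordinates $x_i,x_j$. Put $\xi=\eta/20$. Let $W=1$ with probability $\xi$ on the rectangle, and $W=0$ otherwise. Then
$$J\le\xi p\log\frac1p+2\xi^2p,\qquad I(W;x_i)+I(W;x_j)\ge\xi p\log\frac1{\mu_i(X')\mu_j(X'')}.$$
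So $J-I(W;x_i)-I(W;x_j)\le-\xi p\eta/3$ and $J\le2S\xi p$. It follows that $\Delta\TC(a,\bb)\le-\xi p\eta/3$ and $\Delta I(a;\bb)\le0$. In the piece $W=1$ we multiply the weight by the indicator of the rectangle, so $\Delta\Lambda\le2\xi p$. By \eqref{eq:master}, the left side of \eqref{eq:stable} is at most $-\xi p\omega\eta/(4K)$. As $p\ge\eta e^{-S}$, this is again a contradiction.
\end{proof}

\subsection{Finding a red level}

Let $\pi_j$ be the law of $(a,b_j)$ in a state. A level with marginal $\alpha$ is \emph{red} for the state if, for every $j$, it is supported on pairs with $\red_{\pi_j,\beta_j}\ge\eps/(2n)$, where $\beta_j=\sum_a\alpha(a)\pi_j(\cdot\mid a)$.

\begin{lemma}\label{lem:pack}
Every state with $\Omega\le1$ has a decomposition $W$ into states, depending on $a$, with
$$\Delta\Omega\le6n^2\kappa^3-\frac1u\sum_lI(W;b_l).$$
Apart from one piece of probability at most $2\kappa$, each piece has one of the following types.
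\begin{description}
\item[Type $0$:] the law of $a$ is the marginal of a red $B_h$-level supported on a member of $\cH$.
\item[Type $j\ge1$:] the position $P_j$ is $1$-closed.
\end{description}
\end{lemma}

\begin{proof}
Let $\cF_0$ be the family of red $B_h$-levels on members of $\cH$, and $\cF_j$ the family of $B_h$-levels on members of $\cH^{\pi_j}$. We check the assumption of Lemma \ref{lem:ladder} on the support of $a$. Let $\lambda$ be a $B$-level on a member of $\cH$, with marginal $\alpha$, and define $\beta_j$ as above. For $j\ge1$, let $E_j$ be the set of pairs with $\red_{\pi_j,\beta_j}\le\eps$, and let $E_0$ consist of all other pairs. Some $E_j$ has $\lambda(E_j)\ge1/n$. Restrict $\lambda$ to it, and repeatedly delete vertices $x$ whose remaining marginal is below $\alpha(x)/(4n)$. Mass at least $1/(2n)$ survives. After normalizing, we get a $16n^2B$-level with marginal at most $2n\alpha$. It belongs to $\cF_j$; for $j=0$ this holds because each $\beta_l$ grows by a factor of at most $2n$.

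Let $\mu_a$ be the law of $a$, with anchor $(i,\alpha_0)$. By \eqref{eq:lower}, its depth is at most $2nv$, so the set $\{\mu_a>e^{s/2}\alpha_0\}$ has $\mu_a$-measure at most $\kappa$. Hence every set of $\mu_a$-measure at least $2\kappa$ lies in $\cG_{r_0+R-i}$. Let $i'=i+nR_h+2<R$ and $r=r_0+R-i'$. Apply Lemma \ref{lem:ladder} with $k_0=1$ and $k_j=R_h$, and then Proposition \ref{prop:main} for $h$. We find that every such subset of the support of $a$ supports an $r$-robust distribution of one of two kinds: the marginal of a level in $\cF_0$, or the average of the $r$-robust distributions of a blue complex in some $\cH^{\pi_j}$.

Repeatedly subtract from $\mu_a$ the largest possible multiple of such a distribution, until the support of the remainder has $\mu_a$-measure below $2\kappa$. Each step shrinks the support, so there are at most $N$ pieces. A subtracted distribution $\alpha$ gets the anchor $(i',\alpha)$, and the remainder keeps the old anchor. Then $\Delta_1\le nR_h+3$. The conditional laws $\pi_j(\cdot\mid a)$ do not change, so the pieces have the stated types. Finally, $\Delta I(a;\bb)\le0$, $\Delta\TC(\bb\mid a)=0$ and $\Delta\TC(a,\bb)=-\sum_lI(W;b_l)$, so \eqref{eq:master} gives the bound.
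\end{proof}

\begin{lemma}\label{lem:level}
There is a good state of type $0$.
\end{lemma}

\begin{proof}
Start from a state with $\Omega\le\Omega^*+\kappa^2$, with no index \emph{marked}, and repeat the following. Stop if $\Omega>1$. Otherwise, pass to a random piece given by Lemma \ref{lem:pack}, and stop unless it has type $j$ for an unmarked $j\ge1$. In that case, pass to a random piece given by Lemma \ref{lem:reply}, which we combine with Lemma \ref{lem:game}(ii). In the first alternative of that lemma, mark $j$ and continue. In the second, stop with final value $\Omega'_W$.

There are at most $n$ rounds. The final value is always at least $\Omega^*$, and its mean is at most $\Omega^*+2\kappa^2$. So, with probability $1-O(n\kappa)$, we stop at a good state whose type is $0$ or a marked index. It suffices to show that each $j\ge1$ occurs in this way with probability less than $1/(2n)$.

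Suppose not, and write $b=b_j$. Let $Z$ be the whole history, and $Z_0$ the history up to the marking of $j$. By the chain rule and the negative terms in Lemmas \ref{lem:reply} and \ref{lem:pack},
$$I(Z;b\mid Z_0)+I(Z;b\mid a,Z_0)\le2u\kappa^2,$$
where $Z_0=Z$ if $j$ is never marked. Fix a value of $Z_0$ for which this sum is at most $\kappa^{3/2}$, and for which the outcome in question has conditional probability at least $1/(4n)$. Let $\pi$ be the law of $(a,b)$ at that time, with marginals $\alpha,\beta$ and density $g$. It is $2$-closed, so $\beta$ is the average of the distributions $\beta_1,\dots,\beta_t$ of a blue complex with kernels $g_{kk'}$.

For $k<k'$, some distribution $\alpha_{kk'}$ satisfies $\red_{\pi^T,\alpha_{kk'}}\le\eps$ on the support of $g_{kk'}\,\beta_k\otimes\beta_{k'}$. Put $f_{kk'}(a)=1$ if $\alpha_{kk'}(a)>\alpha(a)/\sqrt\eps$, and otherwise put
$$f_{kk'}(a)=\E_{b\sim\beta_k,\,b'\sim\beta_{k'}}\,g_{kk'}(b,b')g(a,b)g(a,b')\one_{\red}(a,b,b').$$
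Then $f=\sum f_{kk'}$ satisfies $\E_\alpha f\le3t^2\sqrt\eps$.

Let $\pi^Z,\alpha^Z,\beta^Z,g^Z$ be the corresponding objects at the end of the process. As $\E\alpha^Z=\alpha$, we can fix a history $Z$ that ends in a good state of type $j$, with
$$\E_{\alpha^Z}f\le30nt^2\sqrt\eps,\qquad D(\beta^Z\|\beta)+D(\pi^Z\|g\,\alpha^Z\otimes\beta)\le\kappa.$$
Here $\alpha^Z$ is the average of the distributions $\alpha_1,\dots,\alpha_t$ of a second blue complex. The same construction, applied to $\pi^Z$, gives a function $f'(b)$ with $\E_{\beta^Z}f'\le3t^2\sqrt\eps$. Lemmas \ref{lem:good} and \ref{lem:structure} give a kernel $g'$, which is $2\eta$-spread on some $(\alpha',\beta')$, such that $\alpha'$, $\beta'$ and $g'\alpha'\otimes\beta'$ are $2\kappa^{1/3}$-close to $\alpha^Z$, $\beta^Z$ and $\pi^Z$.

Let $\xi=\kappa^{1/7}$. Let $X_1$ be the set where $\alpha'=(1\pm\xi)\alpha^Z$, and $X_2$ the set where $\beta',\beta^Z=(1\pm\xi)\beta$. Their complements have measure at most $\xi$. Put $w=\min(g,g^Z,g')$ on $X_1\times X_2$ and $w=0$ elsewhere. The three measures $g\,\alpha^Z\otimes\beta$, $\pi^Z$ and $g'\alpha'\otimes\beta'$ are $O(\kappa^{1/3})$-close, so $\E_{\alpha^Z\otimes\beta}\,w\ge1-O(\xi)$.

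Condition every $\alpha_i$ on $X_1$ and every $\beta_k$ on $X_2$, and join the two complexes by the kernel $w$. We check that the result is a blue complex of height $h+1$ in $\cH$.
\begin{itemize}
\item Each distribution loses mass at most $t\xi$, so it is $r_0$-robust. The error parameters inside each half at most double.
\item Now $\alpha_i\le3t\alpha'$ and $\beta_k\le3t\beta'$, so $w$ is $18t^2\eta$-spread on $(\alpha_i,\beta_k)$. Its $t^2$ means are at most $1+O(t^2\eta)$, and their average is at least $1-O(\xi)$. So each is at least $1-n^5\eta$.
\item Consider a triple $(a,b,b')$. By spreadness and \eqref{eq:upper}, $\E_{b,b'}\,g_{kk'}(b,b')w(a,b)w(a,b')\le2$ outside a negligible set of $a$. Since $w\le g$, the red mass of the triple is $O(\E_{\alpha_i}f)=O(n^4\sqrt\eps)\le n^{-6}$. Triples $(a,a',b)$ are handled by $f'$ in the same way, using $w\le g^Z$ and $\beta_k\le3t\beta^Z$.
\end{itemize}
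This contradicts the choice of the counterexample.
\end{proof}

\subsection{Adding a vertex}

Take a good state of type $0$, with its level $\lambda$. Apply Lemmas \ref{lem:good} and \ref{lem:structure}. From now on, $\mu$, $\pi_e$ and $\dep(a)$ refer to the resulting state. Its complex has distributions $\alpha,\beta_1,\dots,\beta_m$, kernels $g_e$ and measure $\nu$. We use the index $j$ for the pair $(a,b_j)$. By Lemma \ref{lem:delete}, $I(\pi_j)\le4K$ and $\err\le2n/M$.

\medskip
\noindent\textbf{TWO OPPOSITE TILTS.} Add a copy $a'$ of $a$ to the complex, and let $\nu'$ be its measure. Put
$$\rho_j(a,a')=\E_{b\sim\beta_j}\,g_j(a,b)g_j(a',b)\one_{\red}(a,a',b).$$
Let $\psi=\lambda/(\alpha\otimes\alpha)$ on the pairs where this ratio is at most $2B_0$ and every $\rho_j$ is at least $\eps/(8n)$. Let $\psi=0$ elsewhere.

Then $\psi\,\alpha\otimes\alpha$ is $\delta$-close to $\lambda$. Indeed, let $\tilde\pi$ be the law of $(a,b_j)$ in the state of type $0$, with marginals $\tilde\alpha,\tilde\beta$. The measure $\tilde\pi(a,b)\tilde\pi(a',b)/\tilde\beta(b)$ is $O(\delta^3)$-close to the measure of the complex on $a,a',b_j$. Summing over red triples shows that $\red_{\tilde\pi,\tilde\beta}\,\tilde\alpha\otimes\tilde\alpha$ is $O(\delta^3)$-close to $\rho_j\,\alpha\otimes\alpha$. It remains to use that $\alpha$ is close to $\tilde\alpha$, that $\lambda\le B_0\tilde\alpha\otimes\tilde\alpha$, and that $\lambda$ is red.

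Define
$$T^+=\frac{\psi(a,a')}{\prod_j\rho_j(a,a')},\qquad\nu^+=T^+\prod_j\one_{\red}(a,a',b_j)\,\nu'.$$
Integrate out the vertices $b_j$ one at a time. Each contributes a factor $1\pm8n\delta/\eps$. So the $(a,a')$-marginal of $\nu^+$ is $\sqrt\delta$-close to $\lambda$. For some $Q=B_0n^{O(1)}$, each marginal of $\nu^+$ on at most three coordinates is at most $Q$ times that of $\nu'$, up to negligible mass. Thus, for every pair $e$ of the coordinates $(a,\bb)$, the $e$-marginal of $\nu^+$ is $\delta^{1/4}$-close to a distribution $\sigma_e^+=T_e\pi_e$ with $T_e\le2Q$. Put
$$\sigma_e^-=(1+\gamma)\pi_e-\gamma\sigma_e^+.$$

These distributions are also approximate marginals of a single measure. Let $\bar T_j=\E_\mu(T_j\mid b_j)$, and define
$$\psi_j=T_j-1,\qquad\psi_{jk}=T_{jk}-\bar T_j-\bar T_k+1,\qquad T^-=\prod_e(1-\gamma\psi_e),\qquad\nu^-=T^-\nu.$$
The $\sigma_e^+$ nearly agree on common coordinates, and their $a$-marginals are close to that of $\mu$. Together with Lemma \ref{lem:star}, this shows that $\E_\mu(\psi_j\mid a)$ and $\E_\mu(\psi_{jk}\mid b_j)$ have $L^1$-norm at most $\delta^{1/5}$. Expand $T^-$ to first order in $\gamma$ and apply Lemma \ref{lem:structure}(ii). We find that the $e$-marginal of $\nu^-$ is $\zeta$-close to $\sigma_e^-$, where $\zeta=\gamma^{1.9}$.

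\medskip
\noindent\textbf{A CONCAVE APPROXIMATION OF THE POTENTIAL.} Let $\sigma$ be a distribution on the support of $\pi_j$, with the anchors of $P_j$. Define
$$\Phi_j(\sigma)=F(\sigma)-I(\sigma)/K-D(\sigma_1\|\mu_a)/v-D(\sigma_2\|\mu_{b_j})/u.$$
This function is concave by Lemma \ref{lem:game}(i) and \eqref{eq:chain}. For a family $\sigma=(\sigma_e)$, let
$$\cL(\sigma)=\sum_j\Phi_j(\sigma_j)+\frac2K\sum_j\E_{\sigma_j}\log g_j+\frac\omega K\sum_{j<k}\E_{\sigma_{jk}}\log g_{jk}-\frac m2+\frac{\dep(a)}v,$$
where $\log g_e$ is read as $0$ if $g_e=0$. Then $\cL$ is concave as well.

We claim that
\begin{equation}\label{eq:base}
\cL(\pi)\le\Omega^*+\gamma^2.
\end{equation}
We use the inequality $D(\mu\|\mu')\ge\E_\mu\log f-\log\E_{\mu'}f$. For $\TC(a,\bb)$, take $f=\max(1,\prod_eg_e)$ on the support of $\nu$. For $I(a;\bb)$, take $f=\max(1,\prod_jg_j)$ on the part of this support where $\E_a\prod_jg_j\le2$. Elsewhere take $f=1$. In both cases $\E_{\mu'}f\le3$. As $\mu$ is $\delta^{1/3}$-close to $\nu$, we get $\TC(a,\bb)\ge\sum_e\E\log g_e-3$ and $I(a;\bb)\ge\sum_j\E\log g_j-3$. This gives \eqref{eq:base}.

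\medskip
\noindent\textbf{RETURNING TO PAIRWISE DISTRIBUTIONS.} We give $a'$ the anchor of $a$. A distribution of $(a,a',\bb)$ can be viewed as a state in two ways: either $a$ or $a'$ is the distinguished vertex, and the other one is $b_{m+1}$.

\begin{claim}\label{claim:realize}
There are states $\mu_w$ and weights $p_w\ge0$ of total $1-O(n\zeta)$ such that
$$\sum p_w\Omega(\mu_w)\le\cL(\sigma^-)+\gamma^{1.7}.$$
There are also distributions $\mu_w$ of $(a,a',\bb)$, with weights of the same kind, that are states in both ways, and in each way satisfy
$$\sum p_w\Omega(\mu_w)[m+1,0]\le\cL(\sigma^+)-0.49.$$
\end{claim}

\begin{proof}
We treat both signs together. Let $T=T^\pm$, and let $x$ be the tuple $(a,\bb)$ or $(a,a',\bb)$, respectively. Add $\ell$ copies of each vertex to the complex. Denote the copies by $z$ and the new measure by $\hat\nu$. Let $\Pi$ be the list of colors of all triples that involve a copy. By Lemma \ref{lem:predict}, $\Pi$ predicts the color of each triple of $x$, with error of $\hat\nu$-measure at most $2\ell^{-c}$. The prediction depends only on $z$ and on that triple.

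For the sign $+$, let $\xi_j(z,a,a')$ be the average over $b_j$ of the indicator that the prediction for $(a,a',b_j)$ is wrong, weighted by the kernels joining $b_j$ to $z,a,a'$. Call $(z,a,a')$ \emph{typical} if all $\xi_j\le\ell^{-c/2}$. For the sign $-$, everything is typical. Let $\hat\mu$ be the restriction of $T\hat\nu$ to the typical tuples in which all triples of $x$ are predicted to be red.

Then $\hat\mu$ is $\ell^{-c/3}$-close to the restriction of $T\hat\nu$ to the tuples in which all triples of $x$ are red. For the sign $-$ this is clear, as $T\le2$. For the sign $+$, integrating out all $b_j$ shows that the atypical red tuples have mass $O(nB_0\ell^{-c/2})$. To bound the typical tuples with a wrong prediction on a given triple, integrate out every $b_j$ outside this triple. Here we keep the condition that $(a,a',b_j)$ is red or predicted red. Each such $b_j$ contributes at most $(\rho_j+\xi_j+2\delta)/\rho_j\le1+1/n$, so these tuples have mass at most $Q\ell^{-c}$.

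Integrating out $z$ and using $\err\le2n/M$, we conclude that the $x$-marginal of $\hat\mu$ is $\zeta$-close to $\nu^\pm$. We trim $\hat\mu$ in two ways, losing mass $O(n\zeta)$.
\begin{itemize}
\item Multiply it by functions of $(a,b_j)$ and of $a$ with values in $[0,1]$, so that these marginals become at most $\sigma_j^\pm$ and $\mu_a$. For the sign $+$, do the same with $a'$ in place of $a$, using that $\nu^+$ is symmetric in $a,a'$.
\item For fixed $z$, absorb the kernels joining $x$ to $z$ into the vertex measures. Discard $z$ if one of these measures has mass above $2$, or if the resulting measure of the complex on $x$ without $a$, or without $a'$, has mass above $2$. By Lemma \ref{lem:star}, this loses negligible mass.
\end{itemize}
Split the result according to $w=(z,\Pi)$, obtaining weights $p_w$ and distributions $\mu_w$. Given $z$, each entry of $\Pi$ depends on at most two coordinates of $x$. So $\mu_w$ is pairwise, and it is a state. It equals the product of the vertex measures, the kernels $g_e$, and a pairwise factor at most $\sup T\le e^\ell$, divided by a normalizing constant $Z_w$. Here $p_w/Z_w$ is the measure of $z$ in the complex of copies. By Jensen's inequality,
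$$\sum p_w\log(1/Z_w)\le(2n\ell)^3+2.$$

We now bound the $p_w$-weighted sum of each term of the potential.

\emph{Entropy terms.} Bound $\TC$ by the relative entropy to the product of the normalized vertex measures. Bound the information between $a$ and the other coordinates in the same way, using the complex on $x$ without $a$ as the second factor. As $|\log g_e|\le Y=K/\omega^2$, the second term of the potential exceeds the two corresponding sums in $\cL(\sigma^\pm)$ by at most $O(n^3\zeta/\omega^2)$, apart from the pairs $(a',b_j)$. These add at most $\frac\omega K\sum_j2Q(I(\pi_j)+1)\le10^{-3}$.

\emph{Small terms.} Each coordinate has weighted relative entropy at most $K^5$ from its law under $\mu$, and the weighted total correlation is at most $K^5$. These are insignificant after division by $u$ or $v$. As the $a$-marginal is at most $\mu_a$, the weighted depth of $a$ is at most $\dep(a)+K^5+1$. Also $\Lambda$ contributes at most $n\log N+K^5$, and $\err$ at most $\ell^{-c/3}$. So the last four terms of the potential total at most $\dep(a)/v+\gamma^2$.

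\emph{Game terms.} The $(a,b_j)$-marginals of the $\mu_w$, with one more distribution $\pi'$ of weight $\zeta'=O(n\zeta)$, form a decomposition of $\sigma_j^\pm$. We have $\zeta'\pi'\le2Q\pi_j$, so $\zeta'D(\pi'\|\pi_j)\le1$. Moreover $\zeta'I(\pi')\le\zeta'Y+2$, because the pairs of density above $e^Y$ contribute at most $e^{-K/4}(\log N+K)$ to $I(\pi_j)$. Since $F\ge-1$, we get $\zeta'\Phi_j(\pi')\ge-O(n\zeta/\omega^2)$. By concavity, the weighted sum of $F(P_j)-I(P_j)/K$ is at most $\Phi_j(\sigma_j^\pm)+O(n\zeta/\omega^2)$.

For the sign $+$, the summand with index $m+1$ is at most $-1/2$. Adding up proves the claim.
\end{proof}

\noindent\textbf{THE CONTRADICTION.} The first part of the claim gives $\cL(\sigma^-)\ge\Omega^*-2\gamma^{1.7}$. We have $\pi=(\gamma\sigma^++\sigma^-)/(1+\gamma)$, so concavity and \eqref{eq:base} give
$$\cL(\sigma^+)\le\cL(\pi)+\frac{\cL(\pi)-\cL(\sigma^-)}\gamma\le\Omega^*+\gamma^{0.6}.$$
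By Lemma \ref{lem:delete}, every $\mu_w$ in the second part of the claim has $\Omega[m+1,0]\ge\Omega^*-1/2$ in both ways. Hence some $\mu_w$ has $\Omega[m+1,0]\le\Omega^*-0.4$ in both ways.

Let $P$ be the position of $(a,a')$ in this $\mu_w$. If $F(P)\le0$, then the state with distinguished vertex $a$ has potential at most $\Omega^*-0.4$, which is impossible. Otherwise $G(P^T)<0$ by Lemma \ref{lem:game}(iii). We then apply Lemma \ref{lem:reply} to the state with distinguished vertex $a'$ and to $j=m+1$. This gives $\Omega^*\le\Omega^*-0.4+4\kappa^3$, which is also impossible. Proposition \ref{prop:main} is proved.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $H$ has no clique of size $n$. Let $\cH$ consist of the complete graph on $V$, let $r_0=0$, and let $\cG_0$ be the family of nonempty sets. The uniform distribution on the pairs of distinct elements of a set is a $2$-level, and $B_{h_0}=2$. By induction on $r$, every set of size at least $2e^{r^2s}$ belongs to $\cG_r$. In particular, $V\in\cG_{R_{h_0}}$.

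Proposition \ref{prop:main} gives a blue complex on $2^{h_0}\ge n$ vertices, which we make tidy by Lemma \ref{lem:tidy}. By Lemma \ref{lem:star}, its total measure is $1-o(1)$, while the tuples that contain a red triple have measure $O(n^3\cdot n^{-5})$. So some tuple in its support has only blue triples. Its entries are distinct, because every pair of them is an edge of the complete graph. They form an independent set of size at least $n$.
\end{proof}

\end{document}
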